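\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ag}{\mathcal{A}_{g}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cg}{\operatorname{cov.gen}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[The covering genus of $\Ag$]{Leading exponents of Siegel modular forms and the covering genus of $\Ag$}
\author{Claude}
\date{Autonomous unpublished manuscript}

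\begin{abstract}
We construct Siegel modular forms with prescribed leading Fourier exponent,
and deduce that a curve through a very general point of $\Ag$
has Hodge degree at least $cg^{3/2}$ and genus at least $cg^{5/2}$.
Thus the covering genus of $\Ag$ grows faster than its dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The covering genus $\cg(V)$ of a complex variety $V$ is the least geometric genus
of a curve through a very general point of $V$.
It vanishes exactly when $V$ is uniruled,
and in general it measures how far $V$ is from being so.
In this article we bound this birational invariant from below
for the moduli space $\Ag$ of principally polarized abelian varieties of dimension $g$.

The variety $\Ag$ has dimension $N=g(g+1)/2$.
By the work of Tai \cite{Ta}, Freitag \cite{Fr} and Mumford \cite{Mu},
it is of general type when $g\geq 7$, so $\cg(\Ag)\geq 2$ in this range.
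The problem of making this quantitative,
for $\Ag$ and for the moduli space $\mathcal{M}_g$ of curves,
is part of \cite[Problem 4.4]{BDELU}.
Farkas \cite{Fa} recently answered it for the covering genus of $\mathcal{M}_g$
by proving that $\cg(\mathcal{M}_g)\geq (1-o(1))g$,
a bound linear in the dimension.
We give an answer for $\Ag$.

\begin{theorem}[\S \ref{ssec: genus}]\label{thm: genus}
There is an absolute constant $c>0$ such that
\begin{equation*}
\cg(\Ag) \geq c\, g^{5/2}
\end{equation*}
for all $g\geq 7$.
In particular, $\cg(\Ag)/\dim \Ag \to \infty$ as $g\to\infty$.
\end{theorem}

This comes from a bound on the degree of curves.
Let $X$ be the Satake compactification of $\Ag$
and $\lambda$ be the ample $\Q$-line bundle of modular forms of weight $1$ on $X$.
By a \textit{covering family} we mean a smooth projective family $\mathcal{B}\to S$ of connected curves
over an irreducible variety,
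together with a dominant, generically finite morphism $\mathcal{B}\to X$.

\begin{theorem}[\S \ref{ssec: degree}]\label{thm: degree}
There is an absolute constant $c>0$ such that, for all large $g$,
the members $B$ of any covering family satisfy $\lambda\cdot B\geq c\, g^{3/2}$.
\end{theorem}

In terms of families of abelian varieties, the two theorems read as follows.

\begin{corollary}\label{cor: family}
Let $g$ be large and $A$ be a very general principally polarized abelian variety of dimension $g$.
Suppose that $A$ is a fiber of a non-isotrivial principally polarized family
over an open set of a smooth projective curve $B$.
Then $B$ has genus $\geq cg^{5/2}$,
and the stable Faltings height $\lambda\cdot B$ of the family is $\geq cg^{3/2}$.
\end{corollary}

No condition is imposed on the number or the type of the degenerate fibers.
We do not determine the exact order of growth of $\cg(\Ag)$; see Remark \ref{rem: limit}.

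Earlier genus bounds for curves in Siegel modular varieties,
such as those of Nadel \cite{Na}, Hwang--To \cite{HT} and Brunebarbe \cite{Br},
concern covers of high level and exploit the ramification along the boundary.
For $\Ag$ itself we know of no bound in the literature that tends to infinity with $g$.
The closest work is \cite{Fa}.
There the genus is bounded by a count of parameters:
by Arakelov--Parshin rigidity, the members of a covering family, marked at their degeneration points,
must have about as many moduli as the ambient space.
Such a count cannot give more than a constant multiple of the dimension.
Our gain over the dimension has an arithmetic origin,
namely the action of $\GL_g(\Z)$ at the $0$-dimensional cusp.

\subsection{Outline of proof}\label{ssec: outline}

A generic positive-definite matrix $Y$ orders the Fourier exponents $T$ by the size of $\tr(TY)$.
This defines a valuation of the function field of $\Ag$ with value group $\Z^N$.
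To a covering family we attach a nonzero integral symmetric matrix $a$,
which can be thought of as the direction of the curve at this valuation,
and we prove that
\begin{equation}\label{eqn: intro}
\lambda\cdot B \; \geq \; \frac{\mu}{48}\cdot\frac{|\tr(aT)|}{\tr(TY)}
\end{equation}
for all $T$ in a certain cone.
Here $\mu$ is the minimum of $Y$ on nonzero integral vectors.
We have no control over $a$, but we are free to choose $Y$.
We take it to be the Gram matrix of a lattice of covolume $1$ that has
\begin{itemize}
\item no short vector, so that $\mu$ is of order $g$;
\item no small integral quadratic form, so that the norm of $a$ is at least of order $\sqrt{g}$;
\item no automorphism close to an isometry except $\pm 1$, so that the cone is wide enough to detect the norm of $a$.
\end{itemize}
This gives Theorem \ref{thm: degree}.
Turning modular forms into pluricanonical forms contributes one more factor $g$
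and gives Theorem \ref{thm: genus}.

Valuations defined by Fourier expansion were used by Poor--Yuen \cite{PY}.
Our passage from leading exponents to degrees is related to
the role of lattice width in the gonality of curves (Castryck--Cools \cite{CC})
and to Ito's bounds for Seshadri constants by Okounkov bodies \cite{It}.
Random lattices were brought into the study of abelian varieties by Buser--Sarnak \cite{BS},
and applied to local positivity by Lazarsfeld \cite{La}.

The modular forms are constructed in \S \ref{sec: forms}, and the lattice in \S \ref{sec: lattice}.
These two sections are independent.
They are combined in \S \ref{sec: curves}.

\section{Modular forms and leading exponents}\label{sec: forms}

The goal of this section is Proposition \ref{prop: existence},
which produces modular forms with a given leading exponent.
We assume $g\geq 2$.

\subsection{The valuation}\label{ssec: valuation}

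Let $\mathcal{S}$ be the lattice of half-integral symmetric $g\times g$ matrices.
Its dual for the trace pairing is the lattice of integral symmetric matrices.
We fix a real positive-definite symmetric matrix $Y$
whose $N$ entries $Y_{ij}$, $i\leq j$, are linearly independent over $\Q$, and put
\begin{equation*}
\mu=\min\{\, x^{t}Yx \mid 0\ne x\in\Z^g \,\}.
\end{equation*}
The map $T\mapsto \tr(TY)$ is injective on $\mathcal{S}_{\Q}$.
We write $\Gamma_0\subset\R$ for the image of $\mathcal{S}$.

Consider formal series $F=\sum_T c(T)q^T$,
where $q^T=\exp(2\pi i\tr(TZ))$ and $T$ runs over
positive semidefinite elements of $\mathcal{S}_{\Q}$ with bounded denominator.
Only finitely many such $T$ have $\tr(TY)$ below a given bound.
So we can define
\begin{equation*}
v(F)=\min\{\, \tr(TY) \mid c(T)\ne 0 \,\}, \qquad v(0)=\infty.
\end{equation*}
The minimum is attained at a unique $T$, the \textit{leading exponent} of $F$.
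Hence $v$ is a valuation.
Taking quotients of modular forms of equal weight,
we obtain a valuation of $\C(X)$, trivial on $\C$, with values in $\Gamma_0$.

Let $o\in X$ be the $0$-dimensional cusp.
Fourier expansion identifies the completion of $\mathcal{O}_{X,o}$ with
the ring of all formal series $\sum_{0\leq T\in\mathcal{S}}c(T)q^T$
that are invariant under $T\mapsto \gamma T\gamma^{t}$, $\gamma\in \GL_g(\Z)$
(\cite[V.2.7]{FC}).
On this ring $v\geq0$, and $v$ has a positive lower bound on the maximal ideal.

\begin{definition}
A positive semidefinite matrix $T$ is \textit{reduced} if
$\tr(\gamma T\gamma^{t}Y)\geq \tr(TY)$ for all $\gamma\in\GL_g(\Z)$.
\end{definition}

For a reduced $T\in\mathcal{S}$,
let $H_T\in\hat{\mathcal{O}}_{X,o}$ be the sum of $q^{T'}$ over the $\GL_g(\Z)$-orbit of $T$.
Then $v(H_T)=\tr(TY)$.
We want to approximate $H_T$ by a modular form of controlled weight.

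\subsection{Construction of modular forms}\label{ssec: construction}

We first isolate the cusp by forms of large valuation.
Modular forms are for ${\rm Sp}_{2g}(\Z)$ unless a level is specified.

\begin{lemma}\label{lem: theta}
For every sufficiently divisible $e>0$ there are modular forms $G_1,\dots,G_l$ of weight $12e$
with $v(G_j)\geq e\mu/2$ whose common zero locus in $X$ is finite.
\end{lemma}

\begin{proof}
For an even characteristic $m=(m',m'')\in\{0,1\}^{2g}$, let
\begin{equation*}
\theta_m(Z)=\sum_{x\in\Z^g+m'/2}\exp(\pi i\, x^{t}Zx+\pi i\, x^{t}m''), \qquad f_m=\theta_m^8.
\end{equation*}
The $f_m$ are modular forms of weight $4$ and level $2$, and ${\rm Sp}_{2g}(\Z)$ permutes them.
They have no common zero on the Satake compactification $X(2)$ of level $2$ (\cite[Chapter V]{Ig}).
Since $\lambda$ is ample, they define a finite morphism from $X(2)$ to a projective space.

If $m'\ne0$, then $v(\theta_m)\geq\mu/8$, so $v(f_m)\geq\mu$.
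If $m'=0$, then $v(f_m-1)\geq\mu/2$.
Therefore the forms
\begin{equation*}
h_{m,n}=f_mf_n(f_m-f_n)
\end{equation*}
of weight $12$ all satisfy $v(h_{m,n})\geq\mu/2$.
At a common zero of the $h_{m,n}$, the vector $(f_m)_m$ is proportional to a vector with entries in $\{0,1\}$.
So there are only finitely many common zeros.

Let $\sigma_1,\dots,\sigma_l$ be the elementary symmetric functions of the $h_{m,n}$,
taken over all ordered pairs $(m,n)$.
Then $\sigma_j$ has level $1$ and weight $12j$, and $v(\sigma_j)\geq j\mu/2$.
The $\sigma_j$ vanish simultaneously only where all $h_{m,n}$ do.
We take $G_j=\sigma_j^{e/j}$.
\end{proof}

Let $E$ be the theta series of degree $g$ of the $E_8$ lattice.
It has weight $4$ and constant term $1$.
Thus $v(E)=0$, and $E$ does not vanish at $o$.

\begin{proposition}\label{prop: existence}
There are arbitrarily large weights $k\in 4\Z$ with the following property.
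Every reduced $T\in\mathcal{S}$ with $\tr(TY)<k\mu/48$
is the leading exponent of a modular form of weight $k$.
\end{proposition}

\begin{proof}
We take $e$ as in Lemma \ref{lem: theta} such that $\mathcal{H}=\lambda^{\otimes 12e}$ is a line bundle on $X$.
Let $\mathcal{J}\subset\mathcal{O}_X$ be the base ideal of $G_1,\dots,G_l$,
and $\pi\colon X'\to X$ be its blow-up, with $\mathcal{J}\mathcal{O}_{X'}=\mathcal{O}(-D)$.
The $G_j$ embed $X'$ in $X\times\mathbb{P}^{l-1}$, and $\mathcal{O}(1)$ restricts to $\pi^{*}\mathcal{H}(-D)$.
Hence $\pi^{*}\mathcal{H}^{\otimes2}(-D)$ is ample.
For large $n$ we have $\pi_{*}\mathcal{O}(-nD)=\mathcal{J}^n$,
so Serre vanishing on $X'$ gives $H^1(X,\mathcal{H}^{\otimes 2n}\otimes\mathcal{J}^n)=0$.

Put $k=24en$.
Since $\mathcal{O}_X/\mathcal{J}^n$ has finite support,
the map $F\mapsto F/E^{k/4}$ from modular forms of weight $k$ to
\begin{equation*}
\mathcal{O}_{X,o}/\mathcal{J}_o^n=\hat{\mathcal{O}}_{X,o}/\mathcal{J}_o^n\hat{\mathcal{O}}_{X,o}
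\end{equation*}
is surjective.
We choose $F$ mapping to the class of $H_T$.
The ideal $\mathcal{J}_o$ is generated by the functions $G_j/E^{3e}$, so
\begin{equation*}
v(F/E^{k/4}-H_T)\geq ne\mu/2=k\mu/48>v(H_T).
\end{equation*}
It follows that $v(F)=v(H_T)=\tr(TY)$.
\end{proof}

\section{Choice of the lattice}\label{sec: lattice}

For a lattice $\Lambda$ of rank $r$ in a Euclidean space,
we write $\Lambda^{\vee}$ for its dual in $\Lambda_{\R}$, $\det\Lambda$ for its covolume,
and $\ell_1(\Lambda)\leq\dots\leq\ell_r(\Lambda)$ for its successive minima.
Let $S^2\Lambda$ be the lattice of symmetric operators $a$ on $\Lambda_{\R}$ with $a\Lambda^{\vee}\subset\Lambda$.
The operator norm is denoted by $\|\cdot\|$ and the Hilbert--Schmidt norm by $\|\cdot\|_2$.
The result of this section is the following.

\begin{proposition}\label{prop: lattice}
There is an absolute constant $0<\e<1$ such that, for all large $g$,
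the lattices $L\subset\R^g$ of covolume $1$ with the following properties form a set of positive measure.

(1) $|x|^2\geq\e g$ for every $0\ne x\in L$.

(2) $\|a\|\geq\e\sqrt{g}$ for every $0\ne a\in S^2L^{\vee}$.

(3) $\|\gamma\|_2^2\geq(1+\e)g$ for every $\gamma\in\GL(L)$ other than $\pm1$.
\end{proposition}

It follows from Lemmas \ref{lem: good}, \ref{lem: forms} and \ref{lem: automorphisms}.
Throughout this section $g$ is large,
and $C$ denotes absolute constants, not necessarily the same at each occurrence.
They never depend on $\e$.
We often use that a ball of radius $\rho$ in $\R^n$ has volume $\leq(C\rho/\sqrt{n})^n$.

\subsection{Random lattices}\label{ssec: random}

Let $\mathcal{L}_g$ be the space of lattices of covolume $1$ in $\R^g$,
with its ${\rm SL}_g(\R)$-invariant probability measure.
The map $L\mapsto L^{\vee}$ preserves this measure.
We need three classical facts.
The first is the transference inequality of Banaszczyk \cite{Ba} for a lattice of rank $r$:
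\begin{equation}\label{eqn: transference}
1\leq\ell_1(\Lambda^{\vee})\,\ell_r(\Lambda)\leq r.
\end{equation}
The second is the mean value formula of Siegel \cite{Si} and Rogers \cite{Ro}.
For $k<g$ and a measurable function $\Phi\geq0$ on $(\R^g)^k$,
\begin{equation}\label{eqn: Rogers}
\int_{\mathcal{L}_g}\sum\Phi(y_1,\dots,y_k)\,dL=\int_{(\R^g)^k}\Phi,
\end{equation}
where the sum is over linearly independent $k$-tuples in $L$.

The third is its analogue for primitive sublattices $W\subset L$ of rank $0<r<g$ (see \cite{Th}, \cite{SW}).
Let $[W]$ be the isometry class of $W$ rescaled to covolume $1$.
Then for measurable $\Phi\geq 0$,
\begin{equation}\label{eqn: Thunder}
\int_{\mathcal{L}_g}\sum_W\Phi(\det W,[W])\,dL
=c_{g,r}\int_0^{\infty}\!\!\int_{\mathcal{L}_r}\Phi(D,[\Lambda])\,D^{g-1}\,d\Lambda\,dD.
\end{equation}
The form of the right side is dictated by ${\rm SL}_g(\R)$-invariance, and the constant is
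\begin{equation*}
c_{g,r}=\prod_{i=1}^{r}\frac{b_{g-r+i}}{b_i}, \qquad b_i=\frac{2\pi^{i/2}}{\Gamma(i/2)\zeta(i)},
\end{equation*}
where $\zeta(1)$ is read as $1$.
We have $c_{g,r}=c_{g,g-r}$, and $b_{s+i}/b_i\leq4\pi^{s/2}/\Gamma(s/2)$ for $s\geq2$.
Taking $s=\max(r,g-r)$, we obtain
\begin{equation}\label{eqn: constant}
c_{g,r}\leq(C/g)^{r(g-r)/2}.
\end{equation}

\begin{lemma}\label{lem: good}
There is an absolute constant $0<\delta<1$ such that the following holds with probability tending to $1$ as $g\to\infty$.
Every primitive sublattice $W$ of $L$ or of $L^{\vee}$, of rank $r$, satisfies
\begin{equation}\label{eqn: good}
(\det W)^2\geq(\delta g)^{r(g-r)/g}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqn: Thunder} and \eqref{eqn: constant},
the expected number of $W\subset L$ of rank $0<r<g$ violating \eqref{eqn: good}
is at most $(C\delta)^{r(g-r)/2}$.
The same holds for $L^{\vee}$.
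If $C\delta<1$, the sum over $r$ tends to $0$.
\end{proof}

We call such $L$ \textit{good}.
The case $r=1$ shows that nonzero vectors of $L$ and $L^{\vee}$ then have squared length $\geq\delta g/2$.
This gives (1) of Proposition \ref{prop: lattice} for $\e\leq\delta/2$.
By \eqref{eqn: transference}, a good lattice $L$ contains linearly independent vectors
\begin{equation}\label{eqn: short basis}
x_1,\dots,x_g \quad\text{with}\quad |x_i|\leq\sqrt{2g/\delta}.
\end{equation}

\subsection{Quadratic forms}\label{ssec: quadratic}

We treat nondegenerate forms first, by the classical device of averaging over sublattices of prime index.

\begin{lemma}\label{lem: nondegenerate}
Let $g/2\leq r\leq g$, $n=r(r+1)/2$ and $0<s\leq g$.
The set of $\Lambda\in\mathcal{L}_r$ such that $\ell_r(\Lambda)\leq g$
and $S^2\Lambda$ contains an invertible operator of norm $\leq s$
has measure at most $C^{g^2}(s/\sqrt{g})^n$.
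\end{lemma}

\begin{proof}
An element of $S^2\Lambda$ has integral determinant, so we may assume $s\geq1$.
We choose a prime $p$ with $g^{5r}\leq p\leq2g^{5r}$ and put $t=p^{1/r}$.
The pairs $(\Lambda,\Lambda_0)\in\mathcal{L}_r^2$ with $t\Lambda\subset\Lambda_0$, necessarily of index $p$,
form a homogeneous space of ${\rm SL}_r(\R)$.
For its invariant probability measure, each of the two lattices has the invariant distribution,
and when one is given, the other is uniformly distributed among finitely many possibilities.

First fix $\Lambda$ with $\ell_r(\Lambda)\leq g$, so that $\ell_1(\Lambda^{\vee})\geq1/g$.
By a packing argument, $\Lambda^{\vee}$ has at most $(1+t/3)^r$ nonzero vectors of length $\leq t/(6g)$.
None of them lies in $p\Lambda^{\vee}$.
So each lies in the random index $p$ sublattice $t\Lambda_0^{\vee}$ with probability $\leq1/p=t^{-r}$.
Since $(1/t+1/3)^r\leq1/2$, we have $\ell_1(\Lambda_0^{\vee})>1/(6g)$,
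and hence $\ell_r(\Lambda_0)\leq6g^2$, with probability $\geq1/2$.
At the cost of a factor $2$, it thus suffices to bound the probability of our event
when $\Lambda_0$ is fixed and $\ell_r(\Lambda_0)\leq6g^2$.

For the norm $\|\cdot\|_2$, the lattice $S^2\Lambda_0$ has covolume $\geq1$
and contains $n$ independent vectors of length $\leq72g^4$.
So its covering radius is at most $36ng^4\leq\sqrt{r}st^2$.
Since $\|b\|_2\leq\sqrt{r}\|b\|$,
the number of $b\in S^2\Lambda_0$ with $\|b\|\leq st^2$
is at most the volume of a ball of radius $2\sqrt{r}st^2$, which is at most
\begin{equation}\label{eqn: count}
(Cst^2/\sqrt{g})^n=(Cs/\sqrt{g})^n\,p^{r+1}.
\end{equation}

If $a\in S^2\Lambda$ is invertible with $\|a\|\leq s$,
then $b=t^2a$ is one of these elements, and $b\in S^2(t\Lambda)$.
We estimate the probability of the last condition for a fixed invertible $b$.
As $0<|\det b|\leq s^rp^2<p^3$,
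the kernel of $b\colon\Lambda_0^{\vee}/p\to\Lambda_0/p$ has dimension $\leq2$.
The sublattice $t\Lambda\subset\Lambda_0$ is the kernel of a uniformly distributed nonzero $x\in\Lambda_0^{\vee}/p$.
If $b\in S^2(t\Lambda)$, then $b\Lambda_0^{\vee}\subset t\Lambda$, and so $bx=0$ by the symmetry of $b$.
This has probability $\leq p^{2-r}$.
With \eqref{eqn: count}, the measure in question is at most $2p^3(Cs/\sqrt{g})^n$.
Finally, $p^3\leq8g^{15g}\leq C^{g^2}$.
\end{proof}

\begin{lemma}\label{lem: forms}
Let $\e>0$ be a sufficiently small constant.
The probability that $L$ is good and violates (2) of Proposition \ref{prop: lattice} tends to $0$.
\end{lemma}

\begin{proof}
We assume $\e^2\leq\delta/2$.
Let $L$ be good and $0\ne a\in S^2L^{\vee}$ with $\|a\|\leq\e\sqrt{g}$.
Let $W=L^{\vee}\cap{\rm Im}(a)$, with rank $r$ and covolume $D$.
Since $W^{\vee}$ is the orthogonal projection of $L$ to $W_{\R}$,
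the operator $a$ restricts to an invertible element of $S^2W$.
Its determinant is a nonzero integral multiple of $D^2$.
With \eqref{eqn: good} we get
\begin{equation*}
(\delta g)^{r(g-r)/g}\leq D^2\leq(\e\sqrt{g})^r.
\end{equation*}
This forces $r>g/2$ and $1\leq D\leq g^{r/4}$.

The vectors $ax_i\in W$, with $x_i$ as in \eqref{eqn: short basis}, span $W_{\R}$ and have length $\leq g$.
Hence $\Lambda=D^{-1/r}W$ belongs to the set in Lemma \ref{lem: nondegenerate}
for $s=\e\sqrt{g}D^{-2/r}$.
This set has measure at most $C^{g^2}\e^nD^{-r-1}$.
For $r=g$, the probability of our event is therefore at most $C^{g^2}\e^n$.
For $r<g$, by \eqref{eqn: Thunder} and \eqref{eqn: constant}, it is at most
\begin{equation*}
c_{g,r}\,C^{g^2}\e^n\int_1^{g^{r/4}}D^{g-r-2}\,dD
\;\leq\; c_{g,r}\,C^{g^2}\e^n g^{r(g-r)/4}
\;\leq\; C^{g^2}\e^n.
\end{equation*}
Since $n\geq g^2/8$, the sum over $r$ tends to $0$ when $\e$ is small.
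\end{proof}

\subsection{Automorphisms}\label{ssec: automorphisms}

It remains to exclude automorphisms that are close to isometries.

\begin{lemma}\label{lem: automorphisms}
Let $\e>0$ be a sufficiently small constant.
The probability that $L$ is good and violates (3) of Proposition \ref{prop: lattice} tends to $0$.
\end{lemma}

\begin{proof}
Let $L$ be good and $\gamma\in\GL(L)$, $\gamma\ne\pm1$, with $\|\gamma\|_2^2\leq(1+\e)g\leq 2g$.
Put $k=\lfloor g/16\rfloor$.
Let $\Sigma$ be the set of the vectors $x_i$ in \eqref{eqn: short basis} and their pairwise sums.

\begin{claim}\label{claim}
There are $y_1,\dots,y_k\in\Sigma$ such that the $2k$ vectors $y_i,\gamma y_i$ are linearly independent.
\end{claim}

\begin{proof}
Suppose that a maximal system of this kind has fewer than $k$ members,
and let $U\subset L_{\Q}$ be spanned by its $y_i$ and $\gamma y_i$.
Then $\dim U\leq g/8$, and $y,\gamma y$ are dependent modulo $U$ for every $y\in\Sigma$.
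We choose $x_i$, $i\in I$, forming a basis of $L_{\Q}/U$.
Taking $y=x_i$ and $y=x_i+x_j$, we find $\eta\in\Q$ with $\gamma x_i\equiv\eta x_i$ mod $U$ for all $i\in I$.
So $\beta=\gamma-\eta$ has rank $r\leq2\dim U\leq g/4$.
As a rational eigenvalue of $\gamma$, the number $\eta$ is $\pm1$.
Thus $\beta L\subset L$ and $r>0$.

Let $W=L\cap{\rm Im}(\beta)$ and $W'=L^{\vee}\cap{\rm Ker}(\beta)^{\perp}$.
Then $\beta$ maps $(W')^{\vee}$ injectively into $W$, so $\|\beta\|^r\geq\det W\cdot\det W'$.
By \eqref{eqn: good} we obtain $\|\beta\|\geq(\delta g)^{3/4}$.
For large $g$ this contradicts $\|\beta\|\leq\sqrt{2g}+1$.
\end{proof}

Let $V$ be the $g\times k$ matrix with the columns $y_i$ of Claim \ref{claim}.
In view of \eqref{eqn: Rogers},
it suffices to show that $(V,\gamma V)$ lies in a subset of $(\R^g)^{2k}$,
independent of $L$ and $\gamma$, whose volume tends to $0$.

The columns of $V$ have length $\leq C\sqrt{g}$, so $V$ lies in a set of volume $\leq C^{g^2}$.
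By the Gram--Schmidt process we write $V=PA$,
where $P$ has orthonormal columns and $A$ is triangular with $|\det A|\leq(C\sqrt{g})^k$.
Then $\gamma V=QA$ with $Q=\gamma P$.
For fixed $V$, the map $Q\mapsto QA$ multiplies volumes by
\begin{equation}\label{eqn: Jacobian}
|\det A|^g\leq C^{g^2}g^{gk/2}.
\end{equation}

We complete $P$ to an orthogonal matrix $\tilde{P}$ and write $\gamma\tilde{P}=\tilde{O}\tilde{R}$,
with $\tilde{O}$ orthogonal and $\tilde{R}$ upper triangular with positive diagonal.
Since $\det\tilde{R}=1$, we have $\tr\tilde{R}\geq g$, and so
\begin{equation*}
\|\tilde{R}-1\|_2^2=\|\gamma\|_2^2-2\tr\tilde{R}+g\leq\e g.
\end{equation*}
Therefore the Gram--Schmidt decomposition $Q=OR$ satisfies $\|R-1\|_2^2\leq\e g$.
Integrating column by column in polar coordinates,
we see that the set of all such $Q$ has volume
\begin{equation*}
\prod_{i=1}^k\vol(S^{g-i})\cdot\int\prod_{i=1}^kR_{ii}^{g-i}\,dR,
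\end{equation*}
where $R$ ranges over part of a ball of radius $\sqrt{\e g}$ and dimension $n=k(k+1)/2$.
This ball has volume $\leq(C\e/g)^{n/2}$, and $\vol(S^{g-i})\leq(C/g)^{(g-i)/2}$.
The integrand is at most $\exp(g\sum_i|R_{ii}-1|)\leq e^{g^2}$.
As $n+\sum_i(g-i)=gk$, the set of $Q$ has volume at most $C^{g^2}\e^{n/2}g^{-gk/2}$.

With \eqref{eqn: Jacobian}, the pairs $(V,\gamma V)$ lie in a set of volume $\leq C^{g^2}\e^{n/2}$.
Since $n\geq g^2/600$, this tends to $0$ when $\e$ is small.
\end{proof}

\section{Modular forms and covering curves}\label{sec: curves}

We now prove Theorem \ref{thm: degree} (\S \ref{ssec: degree}) and Theorem \ref{thm: genus} (\S \ref{ssec: genus}).
Let $g$ be large.
We take $L=M\Z^g$ as in Proposition \ref{prop: lattice} and put $Y=M^{t}M$.
By avoiding a set of measure zero,
we may assume that the $Y_{ij}$, $i\leq j$, are linearly independent over $\Q$.
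So \S \ref{sec: forms} applies to $Y$, and $\mu\geq\e g$.

\subsection{The degree inequality}\label{ssec: inequality}

Let $\mathcal{C}$ be the cone of positive multiples of the symmetric matrices $T$ satisfying
\begin{equation}\label{eqn: cone}
MTM^{t}\geq1, \qquad \tr(TY)\leq(1+\e)g.
\end{equation}
Note that $\tr(TY)=\tr(MTM^{t})$.
Thus $\mathcal{C}$ is convex and has nonempty interior.

\begin{lemma}\label{lem: cone}
Every $T\in\mathcal{C}$ is reduced, and $v(\C(X)^{\times})=\Gamma_0$.
\end{lemma}

\begin{proof}
Let $T$ satisfy \eqref{eqn: cone} and $\gamma\in\GL_g(\Z)$, $\gamma\ne\pm1$.
Then $\tilde{\gamma}=M\gamma M^{-1}$ belongs to $\GL(L)$.
By Proposition \ref{prop: lattice} (3),
\begin{equation*}
\tr(\gamma T\gamma^{t}Y)=\tr(\tilde{\gamma}MTM^{t}\tilde{\gamma}^{t})\geq\|\tilde{\gamma}\|_2^2\geq(1+\e)g\geq\tr(TY).
\end{equation*}
So $T$ is reduced.
By Proposition \ref{prop: existence}, $\tr(TY)$ is the value of a function $F/E^{k/4}$
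for every $T\in\mathcal{C}\cap\mathcal{S}$.
These $T$ generate $\mathcal{S}$ because $\mathcal{C}$ has nonempty interior.
\end{proof}

\begin{proposition}\label{prop: inequality}
Let $\mathcal{B}\to S$ be a covering family and $B$ be a member.
There is a nonzero integral symmetric matrix $a$ such that \eqref{eqn: intro} holds for all $T\in\mathcal{C}$.
\end{proposition}

\begin{proof}
Let $K=\C(\mathcal{B})$ and $K_0=\C(S)$.
We extend $v$ to the finite extension $K$ of $\C(X)$.
The value group $\Gamma\subset\R$ of $K$ contains $\Gamma_0$ with finite index, so it is free of rank $N$.
Elements with linearly independent values are algebraically independent over $\C$.
Hence $\Gamma_S=v(K_0^{\times})$ has rank at most $\dim S=N-1$,
and there is a surjective homomorphism $\alpha\colon\Gamma\to\Z$ that vanishes on $\Gamma_S$.
Its restriction to $\Gamma_0\simeq\mathcal{S}$ is nonzero.
So there is a nonzero integral symmetric matrix $a$ with
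\begin{equation*}
\alpha(\tr(TY))=\tr(aT), \qquad T\in\mathcal{S}.
\end{equation*}

Let $\phi\in K^{\times}$ satisfy $\alpha(v(\phi))\ne0$.
The nonzero terms of a polynomial in $\phi$ over $K_0$ have distinct values.
Thus $\phi$ is transcendental over $K_0$, and the value group of $K_0(\phi)$ is $\Gamma_S+\Z v(\phi)$.
The degree of a field extension is at least its ramification index, so
\begin{equation}\label{eqn: ramification}
[K:K_0(\phi)]\geq[\Gamma:\Gamma_S+\Z v(\phi)]\geq|\alpha(v(\phi))|.
\end{equation}
The left side is the degree of $\phi$ on the generic fiber of $\mathcal{B}\to S$.
If $\phi$ is a quotient of two modular forms of weight $k$, this degree is at most $k\,\lambda\cdot B$.

Now let $T\in\mathcal{C}\cap\mathcal{S}$ with $\tr(aT)\ne0$.
We take a large weight $k$ as in Proposition \ref{prop: existence},
and let $j$ be the largest integer with $j\tr(TY)<k\mu/48$.
There is a modular form $F$ of weight $k$ with leading exponent $jT$.
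Applying \eqref{eqn: ramification} to $\phi=F/E^{k/4}$, we obtain
\begin{equation*}
k\,\lambda\cdot B\geq j\,|\tr(aT)|.
\end{equation*}
Letting $k\to\infty$ proves \eqref{eqn: intro} for $T$.
The general case follows by homogeneity and continuity,
since rational points are dense in $\mathcal{C}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: degree}}\label{ssec: degree}

Let $a$ be as in Proposition \ref{prop: inequality}.
Then $\tilde{a}=(M^{t})^{-1}aM^{-1}$ is a nonzero element of $S^2L^{\vee}$,
and $\tr(aT)=\tr(\tilde{a}MTM^{t})$.
By Proposition \ref{prop: lattice} (2),
$\tilde{a}$ has a unit eigenvector $u$ whose eigenvalue has absolute value $\geq\e\sqrt{g}$.
We define $T_0,T_1\in\mathcal{C}$ by
\begin{equation*}
MT_0M^{t}=1, \qquad MT_1M^{t}=1+\e g\,uu^{t}.
\end{equation*}
Then $|\tr(aT_1)-\tr(aT_0)|\geq\e^2g^{3/2}$.
So one of the $T_i$ satisfies $|\tr(aT_i)|\geq\e^2g^{3/2}/2$, while $\tr(T_iY)\leq2g$.
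Since $\mu\geq\e g$, the inequality \eqref{eqn: intro} gives
\begin{equation*}
\lambda\cdot B\geq\frac{\e^3}{192}\,g^{3/2}.
\end{equation*}
This proves Theorem \ref{thm: degree}.
\qed

\begin{remark}\label{rem: limit}
By Minkowski's theorem, the bounds (1) and (2) of Proposition \ref{prop: lattice} are optimal up to the value of $\e$.
Also $|\tr(aT)|\leq\|\tilde{a}\|\tr(TY)$ for all $T\geq0$.
So no other choice of $Y$ improves the exponent obtained from \eqref{eqn: intro},
unless more is known about $a$.
We do not know whether the exponents in Theorems \ref{thm: genus} and \ref{thm: degree} are sharp.
\end{remark}

\subsection{Proof of Theorem \ref{thm: genus}}\label{ssec: genus}

Let $\pi\colon\tilde{X}\to X$ be a projective desingularization.
A modular form $F$ of weight $n(g+1)$ defines a rational $n$-canonical form
\begin{equation*}
\omega(F)=F\cdot\Big(\bigwedge_{i\leq j}dZ_{ij}\Big)^{\otimes n}
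\end{equation*}
on $\tilde{X}$.
By Tai's theorem \cite{Ta}, when $g\geq5$,
the form $\omega(F)$ is holomorphic if $F$ vanishes to order $\geq n$ at the boundary,
that is, if all its Fourier exponents $T$ satisfy $T_{gg}\geq n$.
We use the following standard consequence.

\begin{lemma}\label{lem: canonical}
For $g\geq8$, the class $K_{\tilde{X}}-(g-8)\pi^{*}\lambda$ is $\Q$-effective.
\end{lemma}

\begin{proof}
Let $\Theta=\prod_m\theta_m^8$, where $m$ runs over the even characteristics.
It has weight $2^{g+1}(2^g+1)$.
There are $2^{2g-2}$ factors with $m'_g=1$, and each vanishes to order $1$ at the boundary.
So $\Theta$ vanishes to order $2^{2g-2}$,
and the ratio of its weight to this order is $s=8+2^{3-g}\leq9$.

Let $n$ be sufficiently divisible.
For every modular form $G$ of weight $n(g+1-s)$,
the form $\omega(\Theta^{n/2^{2g-2}}G)$ is holomorphic on $\tilde{X}$.
It is the product of $G$ with a fixed rational section of $nK_{\tilde{X}}-n(g+1-s)\pi^{*}\lambda$.
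The forms $G$ have no common zero, so this section has no pole.
The lemma follows because $g+1-s\geq g-8$.
\end{proof}

Let $g$ be large and $\mathcal{B}\to S$ be a covering family of curves of genus $h$.
After shrinking $S$, we may assume that $\mathcal{B}$ is smooth
and that $\mathcal{B}\to X$ lifts to a morphism $f\colon\mathcal{B}\to\tilde{X}$.
The ramification divisor $K_{\mathcal{B}}-f^{*}K_{\tilde{X}}$ is effective,
and a general member $B$ meets it and the divisor of Lemma \ref{lem: canonical} properly.
Hence
\begin{equation*}
2h-2=K_{\mathcal{B}}\cdot B\geq f^{*}K_{\tilde{X}}\cdot B\geq(g-8)\,\lambda\cdot B\geq\frac{\e^3}{192}(g-8)\,g^{3/2}.
\end{equation*}

The integral curves in $X$ fall into countably many irreducible families with simultaneous normalization.
A very general point of $X$ lies only on members of the dominant ones,
and a dominant family can be cut down to a covering family.
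So our bounds on degree and genus hold for every integral curve through a very general point.
This proves Theorem \ref{thm: genus} for large $g$.
The remaining values $g\geq7$ are covered by decreasing $c$, since $\Ag$ is then of general type.
Corollary \ref{cor: family} follows as well,
because the base $B$ there dominates the normalization of such a curve.
\qed

\end{document}
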